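\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\FA}{\mathrm{(FA)}}
\newcommand{\step}[2]{\medskip\noindent\textbf{#1.} \emph{#2}\par\smallskip}

\begin{document}

\begin{center}
\large\bfseries The splitting threshold and the cubical dimension of random groups
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We prove that for random groups with $m$ relators of length $L$, the threshold for property $\FA$ is at $\log m\asymp L^{2/5}$. In particular few-relator random groups split, while $\FA$ already holds at density $0$. We also prove that at any density $d$, with any number of generators, a random group fixes a point in every $\mathrm{CAT}(0)$ cube complex of dimension at most $e^{cd^2L}$. For small $d$ this is optimal up to the constant $c$.
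\end{abstract}

\section{Introduction}

We work in Gromov's model of random groups, but we allow the number of relators to be any function of their length.

\begin{defin}[{compare \cite[Section 9.B]{Gro}}]
Fix $n\geq 2$. Let $F$ be the free group on $S=\{s_1,\ldots,s_n\}$ and let $R_L\subset F$ be the set of reduced words of length $L$. Let $m=m(L)$ be an integer with $1\leq m\leq (2n-1)^L$. A \emph{random group with $m$ relators} is $G=\langle S|R\rangle$, where $R$ consists of $m$ independent uniform elements of $R_L$. A property holds \emph{with overwhelming probability} (\emph{w.o.p.}) if its probability tends to $1$ as $L\to\infty$.

The choice $m=\lfloor(2n-1)^{dL}\rfloor$ gives the model at \emph{density} $d$. A constant $m$ gives the \emph{few-relator} model.
\end{defin}

A group has \emph{property $\FA$} if it fixes a point whenever it acts on a simplicial tree \cite{Ser}. Dahmani, Guirardel and Przytycki proved the following.

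\begin{theorem}[{\cite[Theorem 1.5]{DGP}}]
\label{old}
At every density $0<d<1$, a random group has property $\FA$ w.o.p.
\end{theorem}

Let $D(G)$ be the least dimension of a $\mathrm{CAT}(0)$ cube complex on which $G$ acts without a global fixed point, with $D(G)=\infty$ if there is none. Then $\FA$ means that $D(G)>1$. Munro extended Theorem \ref{old} to each fixed dimension, provided that there are enough generators.

\begin{theorem}[{\cite[Theorem 1.3]{Mun}}]
For every $D$ there is $n(D)$ such that if $n\geq n(D)$, then at every density $0<d<1$ we have $D(G)>D$ w.o.p.
\end{theorem}

He also removed the condition on $n$ in the model where relators need not be reduced, and asked what happens in the few-relator model. In the other direction, random groups act properly on finite dimensional $\mathrm{CAT}(0)$ cube complexes for $d<\frac16$ \cite{Wis,OW}, and $D(G)$ is finite for $d<\frac14$ \cite{Ash}. Above $\frac14$, Oppenheim \cite{Opp} has established property (T). For relators of fixed length and a growing number of generators, the threshold for $\FA$ was found by Clement and Mackay \cite{CM}.

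\medskip
Two questions remain. How many relators does property $\FA$ need, and how large is $D(G)$? Our main theorem answers the first one.

\begin{theorem}
\label{main}
There are constants $c,C>0$, depending only on $n$, such that the following hold for a random group $G$ with $m$ relators.
\begin{enumerate}
\item[(i)] If $\log m\geq CL^{2/5}$, then w.o.p.\ $G$ has property $\FA$.
\item[(ii)] If $\log m\leq cL^{2/5}$, then w.o.p.\ $G$ does not have property $\FA$. More precisely, $G$ is the fundamental group of a finite graph of finitely generated free groups, and $s_1$ is hyperbolic in its Bass--Serre tree.
\end{enumerate}
\end{theorem}

The same method, together with a different construction, answers the second one.

\begin{theorem}
\label{cubes}
There are constants $c,C>0$, depending only on $n$, such that if $\log m\geq C\sqrt{L\log L}$, then w.o.p.
\begin{enumerate}
\item[(i)] $\log D(G)\geq c(\log m)^2/L$;
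\item[(ii)] $\log D(G)\leq C(\log m)^2/L$, provided that $\log m\leq cL$.
\end{enumerate}
\end{theorem}

In the two classical models these statements read as follows. The first assertion answers Munro's question.

\begin{cor}
Let $n\geq2$.
\begin{enumerate}
\item[(1)] A few-relator random group splits w.o.p., however large the fixed number of relators is.
\item[(2)] There are $c,C,d_0>0$ such that w.o.p.\ $D(G)\geq e^{cd^2L}$ at every density $0<d<1$, and $D(G)\leq e^{Cd^2L}$ at every density $0<d<d_0$.
\end{enumerate}
\end{cor}

We do not determine the best constants, and we do not treat the following intermediate range.

\begin{quest}
What is the order of $D(G)$ when $\log m$ lies between $L^{2/5}$ and $\sqrt{L\log L}$?
\end{quest}

\medskip
Here is the plan of the proofs. As in \cite{DGP}, which builds on \cite{Pri}, we obtain fixed points by showing that every action without one yields a large set of nontrivial words that is described by little data. The relators meet all such sets. Our sets consist of the words along which one can follow a decreasing sequence of halfspaces. This idea is close to the progressing automata of \cite{Mun}. However, our sequences may depend on the whole word, and we allow as many states as a small power of $m$.

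The exponent $\frac25$ comes from actions on trees that resemble an action on a line in a window of size $N$. A relator can be killed by folding its path in such a tree. The folds must start at turns that occur nowhere else, so these turns must have length at least about $\log m$. Such turns are most frequent when $N^2\approx\log m$, and then they appear at the rate $(\log m)^{-3/2}$. All relators contain them when $L(\log m)^{-3/2}$ is much larger than $\log m$. This gives Theorem \ref{main}(ii). Theorem \ref{main}(i) rests on the fact that no action on a tree has a higher rate.

\medskip
Section \ref{runs} contains the probabilistic criterion. We apply it to cube complexes in Section \ref{sec cubes} and to trees in Section \ref{sec trees}. The splittings are built in Section \ref{sec split}, and the cube complexes of small dimension in Section \ref{sec walls}.

Throughout, $L$ is large, and $c,C$ denote positive constants that depend only on $n$ and may change from line to line. The ball of radius $j$ in $F$ is $B(j)$, and the elements of $S^\pm=S\cup S^{-1}$ are \emph{letters}. We regard actions of $G$ as actions of $F$.

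\section{Runs}
\label{runs}

In this section we show that a random walk on a random group rarely follows a decreasing sequence of sets (Proposition \ref{criterion}).

Let $(a_t)_{t\in\mathbb Z}$ be independent uniform letters, and define $g_t\in F$ by $g_0=1$ and $g_t=g_{t-1}a_t$. From here to the end of Section \ref{sec trees}, $\Prob$ and $\E$ refer to this walk. Given its length, $g_t$ is uniform on a sphere of $F$. For $t\geq 0$ the length increases at each step with probability at least $\frac34$. So we can fix an integer $C_0$ such that $T=C_0L$ satisfies $\Prob(|g_T|<2L)\leq(2n-1)^{-L}$. Put
$$r=\left\lfloor\frac{\log m}{400\log(2n-1)}\right\rfloor.$$
Then $r\leq L/400$, and $|B(3r)|\leq m^{1/100}$ when $m$ is large.

\begin{defin}
Let $F$ act on a set $X$ with a base point $x$. A subset $h\subset X$ is \emph{admissible} if there are $y_0,y_1,y\in B(r)$, with $|y_0|$ even and $|y_1|$ odd, such that $y_0x,y_1x\in h$ and $yx\notin h$.

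Let $U$ be a family of subsets of $X$. A \emph{run} in $U$ consists of times $0\leq t_0\leq\ldots\leq t_k\leq T$ and sets $h_0,\ldots,h_k\in U$ such that $t_0\leq r$, $t_k\geq T-r$, $t_{i+1}-t_i\leq r$, and
$$g_{t_0}h_0\supseteq g_{t_1}h_1\supseteq\ldots\supseteq g_{t_k}h_k.$$
\end{defin}

\begin{prop}
\label{criterion}
If $\log m\geq L^{1/3}$, then w.o.p.\ $G$ has the following property. For every action of $G$ on a set with a base point, and every family $U$ of at most $m^{1/20}$ admissible sets, the probability that the walk has a run in $U$ is less than $m^{-1/10}$.
\end{prop}

\begin{proof}
Number the elements of $U$ as $h_1,h_2,\ldots$. The \emph{table} of $U$ records, for all $i,j$ and all $u\in B(r)$, whether $uh_j\subseteq h_i$. There are at most $\exp(m^{1/5})$ possible tables. Given a table, let $Y_{ij}$ be the set of products $u_1\cdots u_k$ of elements of $B(r)$ for which there are indices $i=i_0,\ldots,i_k=j$ such that the table asserts $u_lh_{i_l}\subseteq h_{i_{l-1}}$ for each $l$. Thus $gh_j\subseteq h_i$ for all $g\in Y_{ij}$.

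Let $L'\in[L-3r,L-2r]$, and let $z\in B(2r)$ have the parity of $L-L'$. Each $w\in(Y_{ij}\cap R_{L'})z^{-1}$ is nontrivial, has length at most $L$, and has the parity of $L$. So we can fix a reduced conjugate $s^pws^{-p}\in R_L$, where $s$ is a letter. Let $Z$ be the set of these conjugates. Since $w$ is recovered from its conjugate and $p$, we have $|Z|\geq|Y_{ij}\cap R_{L'}|/L$.

The sets $Z$ do not depend on $R$, and there are at most $\exp(m^{1/4})$ of them. Hence, except with probability $\exp(m^{1/4}-m^{2/3})$, the relators meet every $Z$ with $|Z|\geq m^{-1/3}|R_L|$. Assume this.

Suppose that the walk has a run in $U$ with probability at least $m^{-1/10}$. With probability at least $\frac12m^{-1/10}$ it has a run and also $|g_T|\geq2L$. Then the length of $g_{t_0}^{-1}g_{t_l}$ goes from $0$ to more than $L$ in steps of at most $r$, so it takes a value in $[L-3r,L-2r]$. By the pigeonhole principle there are $t,t',i,j,L'$ with
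$$\Prob(g_t^{-1}g_{t'}\in Y_{ij}\cap R_{L'})\geq m^{-1/4}.$$
Therefore $|Y_{ij}\cap R_{L'}|\geq m^{-1/4}|R_{L'}|$, and $|Z|\geq m^{-1/3}|R_L|$ for every $z$ as above. So each such $z$ is equal in $G$ to an element of $Y_{ij}$, and $zh_j\subseteq h_i$.

By admissibility there are $y,y'\in B(r)$ with $yx\notin h_i$ and $y'x\in h_j$ such that $z=yy'^{-1}$ has the required parity. Then $yx\in zh_j\setminus h_i$, a contradiction.
\end{proof}

\section{Fixed points in cube complexes}
\label{sec cubes}

In this section we prove the following, which implies Theorem \ref{cubes}(i).

\begin{prop}
\label{cube lower}
If $\log m\geq L^{1/3}$, then w.o.p.\ $D(G)>L^{-2}\exp(c(\log m)^2/L)$.
\end{prop}

Fix an odd integer $B\in[r/5,r/4]$ and let $\mu$ be the law of $g_B$. Put $\delta=\exp(-c_1(\log m)^2/L)$, where the constant $c_1$ is so small that $\delta^{T/B}\geq m^{-1/10}$ and $\delta^{-1}\leq m^{1/40}$.

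Assume that $G$ satisfies the conclusion of Proposition \ref{criterion}, and that it acts without a global fixed point on a $\mathrm{CAT}(0)$ cube complex $X$ of dimension $D\leq\delta^{-1}L^{-2}$. We will reach a contradiction. After subdividing, no element exchanges the two sides of a hyperplane. We view halfspaces as sets of vertices, and we write $\hat h$ for the hyperplane bounding $h$. The distance $d$ counts separating hyperplanes.

Let $u$ have law $\mu$. Choose a vertex $x$ minimizing $a=\E\,d(x,ux)$. The support of $\mu$ contains $S$, so $a>0$. Let $\Delta$ be the largest value of $d(x,ux)$.

\begin{lemma}
\label{base}
If a halfspace $h$ does not contain $x$, then $\Prob(ux\in h)\leq\frac12$. Moreover, $\Delta\leq5nBa$.
\end{lemma}

\begin{proof}
Enlarging $h$, we may assume that $x$ has a neighbour $x'\in h$. If $u\hat h\neq\hat h$, then
$$d(x',ux')-d(x,ux)=(1-2\cdot\mathbf 1_{ux\in h})+(1-2\cdot\mathbf 1_{u^{-1}x\in h}).$$
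If $u\hat h=\hat h$, then the left side is $0$ and the right side is $2$. Taking expectations and using minimality gives the first assertion.

For letters $s,s'$ we have $d(sx,s'x)\leq\E\,d(x,g_{B-1}sx)+\E\,d(x,g_{B-1}s'x)\leq4na$. So words of length $2$ move $x$ by at most $4na$. Some $u'$ in the support of $\mu$ has $d(x,u'x)\leq a$, and $u'^{-1}u$ is a product of $B$ words of length $2$. Hence $\Delta\leq a+4nBa$.
\end{proof}

Let $\mathcal H$ be the finite set of halfspaces that separate two points of $B(3B)x$. By Lemma \ref{base}, a halfspace containing $yx$ also contains $yux$ for some $u\in B(B)$ of odd length. So the elements of $\mathcal H$ are admissible.

\begin{lemma}
\label{kernel}
Let $j\in\{1,3\}$. There is no nonempty $U\subseteq\mathcal H$ such that every $h\in U$ satisfies $\Prob(g_{jB}h'\subseteq h\text{ for some }h'\in U)\geq\delta$.
\end{lemma}

\begin{proof}
The condition is preserved if we keep only the minimal elements of $U$. Two of these that both contain $yx$ and both miss $y'x$ are not nested, so their hyperplanes cross. Thus now $|U|\leq D|B(r)|^2\leq m^{1/20}$. Choosing one set every $jB$ steps, we obtain a run with probability at least $\delta^{T/B}\geq m^{-1/10}$. This contradicts Proposition \ref{criterion}.
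\end{proof}

For a function $f$ on the set of hyperplanes, put $\M f(\hat h)=\E f(u^{-1}\hat h)$. The operator $\M$ is symmetric.

\begin{lemma}
\label{correlation}
If $f,f'$ take values in $[0,1]$ and are supported on the hyperplanes of $\mathcal H$, then $\langle \M f,f'\rangle\leq2\delta(\|f\|_1+\|f'\|_1)$.
\end{lemma}

\begin{proof}
Let $H$ be a set of these hyperplanes with $\langle\M\mathbf 1_H,\mathbf 1_H\rangle>2\delta|H|$. This inequality survives the removal of any $\hat h\in H$ with $\M\mathbf 1_H(\hat h)<\delta$. So we reach a nonempty $H$ with $\M\mathbf 1_H\geq\delta$ on $H$, and its halfspaces contradict Lemma \ref{kernel}. Applying this to $H\cup H'$ gives $\langle\M\mathbf 1_H,\mathbf 1_{H'}\rangle\leq2\delta(|H|+|H'|)$. Now integrate over the level sets of $f$ and $f'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cube lower}]
Let $\Omega$ be the set of quadruples $\omega=(u_1,u_2,u_3,k)$, where the $u_i$ lie in the support of $\mu$, and $k$ is a halfspace with
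$$x,\ u_1x\notin k,\qquad u_1u_2x,\ u_1u_2u_3x\in k.$$
Write $k(\omega)=k$ and $g(\omega)=u_1u_2u_3$. Give $\omega$ the weight $\mu(u_1)\mu(u_2)\mu(u_3)$, and give a pair the product of the weights. Once $u_2$ and $u_1^{-1}k$ are fixed, the conditions on $u_1$ and on $u_3$ are independent. Each has probability at least $\frac12$ by Lemma \ref{base}. So the total weight $W$ of $\Omega$ is at least $a/4$. The involution
$$\bar\omega=(u_3^{-1},u_2^{-1},u_1^{-1},g(\omega)^{-1}k^c)$$
preserves $\Omega$ and the weights. We call a pair $(\omega,\omega')$ \emph{disjoint}, \emph{nested} or \emph{crossing} if the halfspaces $k(\omega),k(\omega')$ are. Both miss $x$, so there is no other case.

\step{Step 1}{In a set $Z\subseteq\Omega$ of weight $z\geq W/2$, the disjoint ordered pairs have weight at least $z^2/2D$.}
Let $\chi(\hat h)$ be the probability that $\hat h$ separates $x$ from $ux$, so that $\|\chi\|_1=a$. The quadruples with a given $k$ have weight at most $\M\chi(\hat k)$. If $k(\omega')\subseteq k$, then $g(\omega')x\in k$. The quadruples $\omega'$ with this last property have weight at most
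$$\Delta\,\Prob(g_{3B}x\in k)\leq\Delta(\chi+\M\chi+\M^2\chi)(\hat k).$$
By Lemmas \ref{correlation} and \ref{base}, the nested ordered pairs therefore have weight at most $24\delta a\Delta\leq CB\delta z^2$. This is less than $z^2/2D$, since $BD\delta\leq1/L$.

No $D+1$ hyperplanes cross pairwise. By the weighted Tur\'an theorem \cite{MS}, the crossing ordered pairs in $Z$ have weight at most $(1-1/D)z^2$. The step follows.

\step{Step 2}{There is a nonempty $\Omega'\subseteq\Omega$, invariant under the involution, in which the elements disjoint from any given $\omega\in\Omega'$ have weight at least $W/10D$.}
Start with $\Omega$. As long as some $\omega$ violates the condition in the current set, remove $\omega$ and $\bar\omega$. If everything is removed, then the chosen elements $\omega$ form a set $Z$ of weight $z\geq W/2$. Its disjoint ordered pairs have weight at most $2zW/10D<z^2/2D$, contradicting Step 1.

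\medskip
Let $U=\{k(\omega)^c:\omega\in\Omega'\}$. If $\omega'\in\Omega'$ is disjoint from $\omega$, then
$$g(\omega')\,k(\bar\omega')^c=k(\omega')\subseteq k(\omega)^c.$$
Each triple $(u_1,u_2,u_3)$ occurs in at most $\Delta$ quadruples. So the triples coming from such $\omega'$ have probability at least $W/(10D\Delta)\geq1/(200nBD)\geq\delta$. This contradicts Lemma \ref{kernel} for $j=3$.
\end{proof}

\section{Fixed points in trees}
\label{sec trees}

In this section we prove Theorem \ref{main}(i). It follows from a statement about the free group.

\begin{prop}
\label{tree runs}
Assume that $L^{1/3}\leq r\leq L^{1/2}$, and let $F$ act on a simplicial tree $X$ without a global fixed point. Then there are a base point and a family $U$ of at most $L^5$ admissible sets such that the walk has a run in $U$ with probability at least $\exp(-CLr^{-3/2})$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}(i)]
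Property $\FA$ passes to quotients, so we may discard relators and assume that $m=\lceil\exp(C_*L^{2/5})\rceil$. Then $Lr^{-3/2}\leq CC_*^{-5/2}\log m$. For large $C_*$, an action of $G$ without a fixed point would give a run with probability at least $m^{-1/10}$. By Proposition \ref{criterion}, w.o.p.\ there is no such action.
\end{proof}

Fix an action as in Proposition \ref{tree runs}. We treat $X$ as a metric tree. We first measure the size $N$ of the window in which the action looks like an action on a line.

\begin{lemma}
\label{window}
After rescaling the metric, there are a hyperbolic element $\tau\in B(2)$ of translation length $1$, an isometric parametrization $\Lambda\colon\R\to X$ of its axis, and $N\in[1,r^{3/4}]$ with the following properties. Every letter moves $x=\Lambda(0)$ by at most $4$, and:
\begin{enumerate}
\item[(a)] If $N>1$, there is a homomorphism $\varphi\colon F\to\mathrm{Isom}(\R)$ such that $s\Lambda(y)=\Lambda(\varphi(s)y)$ for $s\in S^\pm$ and $|y|\leq N$, and $\sum_{s\in S^\pm}\varphi(s)0=0$.
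\item[(b)] If $N<r^{3/4}$, then for each $\e=\pm1$ there is $u_\e\in B(4)$ such that $u_\e\Lambda(\e y)\notin\Lambda$ for all $y\geq N+101$.
\end{enumerate}
\end{lemma}

\begin{proof}
The choice of $\tau$ is standard (compare \cite{Ser,BF}). Let $\lambda$ be the largest translation length $\|\cdot\|$ of an element of $B(2)$. The set of points that $s$ moves by at most $\lambda$ is the $\frac12(\lambda-\|s\|)$-neighbourhood of the axis or fixed set $X_s$. If $X_s\cap X_{s'}=\emptyset$, then $\|ss'\|=\|s\|+\|s'\|+2d(X_s,X_{s'})$. So these neighbourhoods meet pairwise, and have a common point. Hence $\lambda>0$, and we rescale it to $1$. Let $\tau$ realize it. The common point is within $\frac12$ of the axis, and its projection $\Lambda(0)$ is moved by at most $2$ by every letter.

For $u\in B(4)$, the function $y\mapsto d(u\Lambda(y),\Lambda)$ is a constant plus the distance to an interval, and this interval is a point if the constant is positive. The value at $0$ is at most $8$. So if the function is positive at $\e y$ with $y\geq10$, then it increases from there on. Let $N_\e$ be the supremum of the $y\geq10$ with $B(3)\Lambda(\e y)\subset\Lambda$, or $10$ if there are none. If $N_\e<\infty$, some $u_\e\in B(3)$ sends $\Lambda(\e y)$ off $\Lambda$ for all $y\geq N_\e+1$. We may assume that $N_+\geq N_-$. If $N_+\leq100$, we take $N=1$.

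Otherwise each letter $s$ maps $\Lambda[10,N_+]$ into $\Lambda$. So $s\Lambda(y)=\Lambda(\varphi(s)y)$ on the whole interval where $s\Lambda(y)\in\Lambda$, for an isometry $\varphi(s)$ of $\R$. We have $|\varphi(s)0|\leq2$ and $\varphi(s^{-1})=\varphi(s)^{-1}$.

Suppose that all $\varphi(s)$ are translations. The letters map $\Lambda[20-N_-,N_+]$ into $\Lambda$. We move the origin to the midpoint of this interval and let $N$ be its half-length, after passing to a subinterval of length $2r^{3/4}$ if it is longer than that.

Suppose that some $\varphi(s_0)$ is a reflection. Since $ss_0\in B(3)$ for each letter $s$, the letters map $\Lambda[2-N_+,N_+]$ into $\Lambda$. If $N_+<\infty$, then one of $s_0$ and $u_+s_0$ sends $\Lambda(-N_+-3)$ off $\Lambda$, and we take it as $u_-$. We move the origin, by at most $1$, to the average of the centres of the reflections $\varphi(s)$, $s\in S^\pm$. We put $N=\min\{N_+-3,r^{3/4}\}$.
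\end{proof}

Let $\pi\colon X\to\R$ be the coordinate of the nearest point projection to $\Lambda$. The element $\tau$ shifts $\pi$ by $1$. In case (a), the mean $\sigma^2$ of $(\varphi(s)0)^2$ over the letters is at least $1/8n$, because $|\varphi(\tau)0|=1$. In case (b), the set $\{\e\pi\geq N+101\}$ is sent by $u_\e$ into one branch off $\Lambda$. As $u_\e$ moves $x$ by at most $16$, and maps $\Lambda[16-N,N-16]$ into $\Lambda$ when $N>1$, we obtain:
\begin{equation}
\label{turn}
\pi\text{ is constant on }u_\e\{\e\pi\geq N+101\},\text{ and there }\big||\pi|-N\big|\leq117.
\end{equation}
Put $N_0=10^4$ and $p_\e=\Lambda(\e N)$. The last estimate below is the source of the exponent in Theorem \ref{main}.

\begin{lemma}
\label{estimates}
Assume that $N<r^{3/4}$. There is an integer $b\leq CN^2\log L$ such that
\begin{enumerate}
\item[(i)] $\Prob\big(d(g_tx,z)<d(x,z)+20\big)\leq L^{-10}$ for all $z\in X$ and $t\geq b$.
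\end{enumerate}
If also $N\geq N_0$, then for $\e,\e'=\pm1$ we have
\begin{enumerate}
\item[(ii)] $\Prob\big(d(g_tx,p_\e)\leq10\text{ for some }t\geq0\big)\leq C/N$;
\item[(iii)] $\sum_{t>r}\Prob\big(d(p_\e,g_tp_{\e'})\leq10\big)\leq C\min\{N^2r^{-3/2},Nr^{-1}\}$.
\end{enumerate}
\end{lemma}

The proof uses a Lyapunov function for the Markov chain $z_t=g_t^{-1}z$, which is moved by a uniform letter at each step. Assume that $N<r^{3/4}$. If $N<N_0$, put $\Psi(z)=d(x,z)$ and $E=X$. If $N\geq N_0$, put
$$\Psi(z)=d(x,z)-f(|\pi(z)|),\qquad E=\{|\pi|\geq N-200\}.$$
Here $f(0)=0$, and $f'$ equals $1$ up to $N-40$, decreases linearly to $0$ on $[N-40,N-10]$, and vanishes afterwards. In both cases $\Psi\geq0$ and $0\leq d(x,z)-\Psi(z)\leq N$.

\begin{sublemma}
\label{drift}
A letter changes $\Psi$ by at most $8$, and does not change it at points outside $E$. There are positive constants $k,\eta,c$ such that $V=e^{-\eta\Psi}$ satisfies $\E V(z_k)\leq(1-c)V(z)$ for all $z\in E$. If $N\geq N_0$, we can take $k=500$.
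\end{sublemma}

\begin{proof}
Once the increments are bounded, it suffices to show that $\E\Psi(z_k)\geq\Psi(z)+c$ on $E$, and to take $\eta$ small.

\step{Case 1}{$N\geq N_0$.}
If $|\pi(z)|<N$, then $\pi(sz)=\varphi(s)\pi(z)$ and $d(sz,\Lambda)=d(z,\Lambda)$ for each letter $s$. In particular $\Psi(sz)=\Psi(z)$ if $|\pi(z)|\leq N-44$.

If $|\pi(z)|\geq4$, then $\xi_s=d(x,sz)-d(x,z)$ equals $\pm\varphi(s^{-1})0$, with a sign independent of $s$. So it has mean $0$ and variance $\sigma^2$. For $4\leq|\pi(z)|<N$ we have $|\pi(sz)|=|\pi(z)|+\xi_s$. For $|\pi(z)|\geq N$ we have $|\pi(sz)|\geq N-4$, so the value of $f$ does not change.

Since $f$ is concave, $\Psi(z_t)$ is a submartingale with increments at most $8$. Its mean increment is $\sigma^2/60$ in the zone $N-36\leq|\pi|\leq N-14$. By (\ref{turn}), any $z\in E$ is moved into this zone by $\tau^j$ or $\tau^ju_\e$ with $|j|\leq200$. So the chain visits the zone before time $500$ with probability at least $(2n)^{-500}$, which gives the claim.

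\step{Case 2}{$N<N_0$.}
Let $\M$ be the average of the letters acting on $L^2(X)$, for the length measure. The usual ping-pong argument gives $\|\M\|\leq1-c$, as follows. Let $\psi\geq0$ be a unit vector, and put $\zeta=\max_s\|s\psi-\psi\|_2$. A letter changes the $\psi^2$-measure of any set by at most $2\zeta$. The slab $\pi^{-1}[y,y+1)$ is the difference of a set and its translate by $\tau^{\pm1}$, so it has measure at most $4\zeta$. By (\ref{turn}), each of the sets $\{\e\pi\geq N+101\}$ has measure at most $12\zeta$. Summing up, we get $\zeta\geq c$, hence $\langle\M\psi,\psi\rangle\leq1-c$. This bounds the norm, since $\M$ is symmetric and preserves positivity.

Let $o$ be the length of $[x,g_tx]\cap[x,z]$. If $o\geq j+1$, then the unit subsegment of $[x,z]$ at distance $j$ from $x$ is covered by segments $[g_ix,g_{i+1}x]$ with $i\geq j/4-1$. Its expected intersection with the $i$-th of them has length at most $2\|\M\|^i$. So $\Prob(o\geq j+1)\leq Ce^{-cj}$, and $\E o\leq C_1$ for a constant $C_1\geq 1$, uniformly in $z$ and $t$.

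Fix an integer $j\geq48C_1$, and cut $[0,k]$ into slots of length $j|\tau|$. A slot $[t,t']$ is a \emph{hit} if its letters spell $\tau^j$. A hit is \emph{spoiled} if the segment $[g_tx,g_{t'}x]$, which has length $j$, overlaps $[x,g_tx]$ or $[g_{t'}x,g_kx]$ in length at least $j/3$. A given hit is spoiled with probability at most $6C_1/j\leq\frac18$. The number of hits is binomial. If $k$ is a large constant, it exceeds half of its mean with probability at least $\frac34$, while the number of spoiled hits reaches that value with probability at most $\frac14$.

So with probability at least $\frac12$ there is an unspoiled hit, and then $d(x,g_kx)\geq j/3$. Therefore
$$\E\,d(g_kx,z)-d(x,z)=\E\,d(x,g_kx)-2\E o\geq j/6-2C_1\geq1.\qedhere$$
\end{proof}

Let $\theta_0$ be the first time that $z_t\in E$, and let $\theta_{j+1}$ be the first such time $t\geq\theta_j+k$. Put $w_j=\theta_{j+1}-\theta_j-k$. The function $\Psi(z_t)$ is constant up to time $\theta_0$ and on each waiting period $[\theta_j+k,\theta_{j+1}]$. Hence, conditionally on the past up to $\theta_j$,
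\begin{equation}
\label{contraction}
\E V(z_{\theta_{j+1}})=\E V(z_{\theta_j+k})\leq(1-c)V(z_{\theta_j}).
\end{equation}

\begin{sublemma}
\label{waiting}
From any point, the expected time to enter $E$ is at most $CN^2$. Conditionally on the past up to $\theta_j+k$, we have $\E w_j\leq CN$ and $\E w_j^{3/2}\leq CN^2$. If $N\geq N_0$, the conditional probability that $|\pi(z_t)|\leq N/2$ at some time in $[\theta_j+k,\theta_{j+1}]$ is at most $C/N$.
\end{sublemma}

\begin{proof}
We may assume that $N\geq N_0$. Outside $E$, the process $\pi(z_t)^2-\sigma^2t$ is a martingale. So the expected entrance time from $z\notin E$ is at most $(N^2-\pi(z)^2)/\sigma^2$. At time $\theta_j+k$ we have $|\pi|\geq N-2200$, which gives $\E w_j\leq CN$. The Markov property then gives $\E w_j^2\leq2\E w_j\cdot CN^2\leq CN^3$, and Cauchy--Schwarz gives $\E w_j^{3/2}\leq CN^2$. Finally, $N-|\pi(z_t)|$ is a nonnegative martingale until it reaches $N/2$ or the chain enters $E$, and it starts at a value at most $2200$.
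\end{proof}

\begin{proof}[Proof of Lemma \ref{estimates}]
(i) Suppose that $\theta_j\leq t<\theta_{j+1}$ and $d(x,z_t)<d(x,z)+20$. Then $\Psi(z_{\theta_j})\leq\Psi(z)+N+C$. By (\ref{contraction}), this has probability at most $(1-c)^je^{\eta(N+C)}$. The sum over $j\geq J$ is at most $L^{-11}$ for some $J\leq CN\log L$.

By Sublemma \ref{waiting}, any time interval of length $CN^2$ contains at least $N$ of the $\theta_j$ with probability at least $\frac12$, conditionally on the past. By Chernoff's bound, $\Prob(\theta_J>b)\leq L^{-11}$ for some $b\leq CN^2\log L$.

(ii) Take $z=p_\e$, so that $\theta_0=0$. If $d(x,z_t)\leq10$, then $t$ lies in a waiting period $[\theta_j+k,\theta_{j+1}]$ during which $|\pi|$ drops below $N/2$, and $\Psi(z_{\theta_j+k})\leq10$. For given $j$ this has probability at most $C(1-c)^j/N$. Sum over $j$.

(iii) Again take $z=p_\e$. If $t>r$ and $d(z_t,p_{\e'})\leq10$, then $z_t\in E$ and $\Psi(z_t)\leq C$. So $\theta_j\leq t<\theta_j+k$ for some $j$ with $V(z_{\theta_j})\geq c$ and $\theta_j>r/2$. For $a\in\{1,\frac32\}$ the sum in (iii) is thus at most
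$$Cr^{-a}\sum_j\E\big[V(z_{\theta_j})\theta_j^a\big]\leq Cr^{-a}\sum_jj\sum_{i<j}\E\big[V(z_{\theta_j})(k+w_i)^a\big].$$
The value $V(z_{\theta_{i+1}})$ is already known at time $\theta_i+k$. By (\ref{contraction}) and Sublemma \ref{waiting}, the last expectation is therefore at most $C(1-c)^jN^{2a-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tree runs}]
Let $K=\Lambda[-N,N]$ if $N\geq N_0$, and $K=\bigcup_{s\in S^\pm}[x,sx]$ otherwise. In both cases $K$ is a subtree containing all $[x,sx]$. Put $K_t=g_tK$ and $x_t=g_tx$. Choose a set $\mathcal N\subset K$ of at most $CNL^3$ points, none of them a vertex of $X$, that meets every segment of length $L^{-3}$ in $K$. Let $U$ consist of the two components of $X\setminus\{y\}$, for all $y\in\mathcal N$.

Each $h\in U$ contains a ray of $g\Lambda$ for some $g\in B(1)$. So it contains $g\tau^jx$ and $g\tau^js_1x$ for some $j=\pm\lceil N+20\rceil$. The same holds for the opposite component, so $h$ is admissible.

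We will use the following \emph{rounding}. Suppose that an oriented segment of length $L^{-3/2}$ lies in $K_t$ for at most $T+1$ consecutive times $t$. Then we can choose in it points $y_t\in g_t\mathcal N$, each one further than the previous one. The forward components of $X\setminus\{y_t\}$ decrease, and have the form $g_th_t$ with $h_t\in U$.

\step{Step 1}{The case $N=r^{3/4}$.}
The process $S_t=\varphi(g_t)0$ is a martingale with increments at most $4$ and conditional variance $\sigma^2$. If $|S_t|\leq N-1$ on $[0,T]$, then by induction $\Lambda[0,1]\subset K_t$ for all these $t$, and rounding gives a run.

The increment of $S_t$ over $j$ steps has mean $0$, variance $\sigma^2j$ and fourth moment at most $Cj^2$. So it has either prescribed sign with probability at least some $c_0>0$. For $j=\lfloor cN^2\rfloor$ with $c$ small, Kolmogorov's inequality shows that $S_t$ moves by $N/3$ during these steps with probability at most $c_0/2$. Thus from $[-N/3,N/3]$, with probability at least $c_0/2$, it stays in $[-2N/3,2N/3]$ and ends in $[-N/3,N/3]$. Iterating, we get a run with probability at least $\exp(-CL/N^2)$, as required.

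\medskip
From now on $N<r^{3/4}$. Note that $b\leq L/10$. Let $A_t$ be the event that at least one of the following holds.
\begin{enumerate}
\item[(1)] There are $t_1<t<t_2$ with $t-t_1,\,t_2-t\in[b,2b]$ and
$$d(x_{t_1},x_{t_2})<\max\{d(x_{t_1},x_t),d(x_t,x_{t_2})\}+20.$$
\item[(2)] $N\geq N_0$, and there are signs $\e,\e'$ and times $\alpha\in(t+r,t+2b]$, $t_1\in[t-2b,t]$, $t_2\in[\alpha,\alpha+2b]$ such that $d(x_{t_1},g_tp_\e)$, $d(g_tp_\e,g_\alpha p_{\e'})$ and $d(g_\alpha p_{\e'},x_{t_2})$ are all at most $10$.
\end{enumerate}

\step{Step 2}{With probability at least $\exp(-CLr^{-3/2})$, no $A_t$ with $-3b\leq t\leq T+3b$ occurs.}
By Lemma \ref{estimates}(i), applied forwards and backwards in time, (1) has probability at most $L^{-7}$. For fixed $\alpha$, the three conditions in (2) depend on disjoint sets of letters. So by Lemma \ref{estimates}(ii) and (iii),
$$p:=\Prob(A_t)\leq C\min\{r^{-3/2},(Nr)^{-1}\}.$$
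The event $A_t$ depends only on the letters with indices in $(t-2b,t+4b]$, and $pb\leq CN(\log L)/r\to0$. Hence $(1-2p)^{12b}\geq\frac12$. By the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}, all these events fail with probability at least $(1-2p)^{T+6b+1}$.

\step{Step 3}{If none of these events occurs, then there is a run in $U$.}
All times below lie in $[-3b,T+3b]$. First we claim that
\begin{equation}
\label{far}
d(x_t,x_{t'})\geq20\quad\text{whenever }t'-t\geq2b.
\end{equation}
Cut $[t,t']$ into at least two intervals of lengths in $[b,2b]$, and consider the corresponding broken geodesic. As (1) fails, consecutive segments of lengths $d_1,d_2$ overlap in length at most $\frac12(\min\{d_1,d_2\}-20)$. So after cancellation each segment keeps length at least $20$, and the result is a geodesic.

Let $\gamma=[x_{-3b},x_{T+3b}]$. Call $q\in\gamma$ \emph{generic} if the forward subsegment of length $L^{-3/2}$ starting at $q$ lies in every $K_t$ that contains $q$. Each $K_t\cap\gamma$ is connected, so the other points have total length at most $CL^{-1/2}$. Choose generic points $q_1,\ldots,q_l$ in order along $\gamma$, with consecutive distances in $[1,2]$, and with $q_1,q_l$ within $3$ of the respective endpoints.

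Let $t_i$ be the last time with $q_i\in[x_{t_i},x_{t_i+1}]$. Then $q_i\in K_{t_i}$ and $t_i\leq t_{i+1}$. By (\ref{far}) we have $t_{i+1}-t_i<2b$, $t_1<0$ and $t_l>T$.

We claim that there are times $t_i\leq\beta_i\leq\alpha_{i+1}\leq t_{i+1}$ with $\alpha_{i+1}-\beta_i\leq r$, such that $q_i\in K_t$ on $[t_i,\beta_i]$ and $q_{i+1}\in K_t$ on $[\alpha_{i+1},t_{i+1}]$. If $N<N_0$, then $2b\leq r$, and we take $\beta_i=t_i$ and $\alpha_{i+1}=t_{i+1}$.

If $N\geq N_0$, we take $\beta=\beta_i$ as large as possible and then $\alpha=\alpha_{i+1}$ as small as possible. Suppose that $\alpha-\beta>r$. Then $q_i\in K_\beta\setminus K_{\beta+1}$, so by Lemma \ref{window}(a) the point $q_i$ is within $4$ of some $g_\beta p_\e$. Likewise $q_{i+1}$ is within $4$ of some $g_\alpha p_{\e'}$. Thus (2) holds at time $\beta$, with the times $t_i$ and $t_{i+1}$. This contradiction proves the claim.

Put $\alpha_1=t_1$ and $\beta_l=t_l$. Apply rounding to the forward subsegment at $q_i$ during $[\alpha_i,\beta_i]$, for each $i$. Concatenate the resulting sequences and keep the terms with times in $[0,T]$. This is a run.
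\end{proof}

\section{Splitting groups with few relators}
\label{sec split}

In this section we prove Theorem \ref{main}(ii) by constructing a track, in the sense of Dunwoody \cite{Dun}, in a presentation complex of $G$. From now on probabilities refer to the relators. Put $\ell=\log(mL)$ and $P=9\lceil\ell\rceil$. The \emph{cyclic relators} are the cyclic reductions of the relators, viewed as cyclic words. We need the usual small cancellation estimate.

\begin{lemma}
\label{pieces}
Assume that $P\leq L/10$. W.o.p.\ cyclic reduction removes at most $P$ letters from each end of a relator, and no word of length $P$ occurs at two different places in the cyclic relators and their inverses.
\end{lemma}

\begin{proof}
Two given places in the relators and their inverses carry the same word of length $P/3$ with probability at most $(2n-1)^{-P/3}$. Indeed, each letter of the later occurrence is prescribed by an earlier letter, and a reduced word cannot overlap its inverse. There are at most $4m^2L^2$ pairs of places, so w.o.p.\ this never happens. This gives the first assertion. Two occurrences of a word of length $P$ in cyclic relators contain a common subword of length $P/3$ avoiding both seams, which gives the second.
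\end{proof}

Assume that $\ell\leq c_2L^{2/5}$, and put $N=\lceil C_2\sqrt P\rceil$. The constant $C_2$ is large, and $c_2$ is small in terms of $C_2$.

Let $\Gamma$ be the graph with vertices $0,\ldots,N$, with an edge labelled $s_1$ from $i$ to $i+1$ for $i<N$, and with loops labelled $s_2,\ldots,s_n$ at each vertex. Let $\Gamma^-$ and $\Gamma^+$ be the full subgraphs on $0,\ldots,N-1$ and on $1,\ldots,N$. Form $X_0$ by attaching $\Gamma^-\times[0,1]$ to $\Gamma$, along the identity of $\Gamma^-$ at one end and along the shift $\Gamma^-\to\Gamma^+$ at the other. The group $\pi_1X_0$ is generated by $s_1$ and elements $s_{j,i}$, for $2\leq j\leq n$ and $0\leq i\leq N$, subject to $s_1s_{j,i}s_1^{-1}=s_{j,i+1}$. So the labels identify it with $F$.

We \emph{lift} a reduced word to $X_0$ by reading it in $\Gamma$ from some vertex. When we have to read $s_1$ at $N$, we first cross the cylinder from $N\in\Gamma^+$ to $N-1\in\Gamma^-$. When we have to read $s_1^{-1}$ at $0$, we first cross it from $0\in\Gamma^-$ to $1\in\Gamma^+$. The paths in $\Gamma$ between consecutive crossings are \emph{syllables}.

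A syllable between crossings in opposite directions is a \emph{turn}. A turn from $N-1$ to $0$ has the form $uv$, where $v$ lies in $\Gamma^-$, and $u$ is a loop at $N-1$ whose first and last edges are outside $\Gamma^-$. A turn from $1$ to $N$ has the same form with respect to $\Gamma^+$. A turn is \emph{long} if $|u|\geq3P$.

\begin{lemma}
\label{three turns}
W.o.p.\ every cyclic relator has a closed lift containing three long turns that divide it into three arcs whose numbers of crossings satisfy the strict triangle inequalities.
\end{lemma}

\begin{proof}
Extend a relator to an infinite random reduced word, and lift it from the vertex $0$. Let $H_t$ be the exponent sum of $s_1$ in the first $t$ letters. Then $H_t+(H_t-H_{t-1})/(2n-2)$ is a martingale with bounded increments and with conditional variance at least $c$. We estimate exit probabilities and exit times by optional stopping.

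Suppose that we have just crossed the cylinder and arrived at $N$; the other direction is symmetric. Consider the following successive events.
\begin{itemize}
\item We read $s_2s_1^{-10}$ and then reach $\lfloor N/2\rfloor$ before $N$. This has probability at least $c/N$.
\item We stay within $N/4$ of that vertex for $3P$ steps. By Kolmogorov's inequality this has probability at least $\frac12$, if $C_2$ is large.
\item We return to $N$ before visiting $0$. This has probability at least $c$.
\item We read $s_2s_1^{-10}$ and then make a crossing at $0$ before returning to $N$. This has probability at least $c/N$.
\end{itemize}
So, given the past, each syllable is a long turn with probability at least $c/N^2$. Hence there is $M\leq CN^2\ell$ such that w.o.p., for all relators, any $M$ consecutive syllables contain a long turn.

In a block of $CN^2$ letters, $H_t$ moves by $2N$ with conditional probability at least $\frac12$, and this forces $N$ crossings. By Chernoff's bound, the number $k$ of crossings of a relator is at least $cL/N$, except with probability $\exp(-cL/N^2)\leq(mL)^{-2}$. Since $NM\leq C\ell^{5/2}$ and $c_2$ is small, w.o.p.\ $k\geq100(M+P+N)$ for all relators.

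Compare two lifts of one word. As long as their positions differ, they do not cross simultaneously, and each crossing reduces their distance by $1$. So they coincide after at most $N$ crossings. In particular the endpoint of a lift of the cyclic reduction does not depend on the starting point, so one of these lifts is closed. By Lemma \ref{pieces}, it differs from the lift of the relator only in the first $P+N$ and the last $P$ crossings of the latter, and it has at most $N$ other crossings. We choose long turns within $M$ syllables of the positions $k/6$, $k/2$ and $5k/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Assume the conclusions of Lemmas \ref{pieces} and \ref{three turns}. Attach discs to $X_0$ along the closed lifts, obtaining a complex $X$ with $\pi_1X=G$. Let $\Sigma_0=\Gamma^-\times\{\frac13,\frac23\}$.

The three chosen turns divide the boundary of a disc into arcs that meet $\Sigma_0$ in even numbers $e_1,e_2,e_3$ of points. Around the turn between the arcs $i$ and $j$ draw $\frac12(e_i+e_j-e_l)>0$ nested disjoint chords, where $\{i,j,l\}=\{1,2,3\}$. These chords pair off all the points. They cut the disc into three bigons, some rectangles, and one region with three chords.

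Let $\Sigma$ be the union of $\Sigma_0$ and all the chords. Along the boundary of a disc, the arcs between points of $\Sigma_0$ are alternately syllables and middle thirds of crossings. All boundary arcs of one region are of the same kind. So $\Sigma$ is two-sided, and it cuts $X$ into two connected pieces $X_1\supset\Gamma$ and $X_2\supset\Gamma^-\times\{\frac12\}$. The bigons lie in $X_1$.

Put $\Gamma_1=\Gamma$ and $\Gamma_2=\Gamma^-$. The piece $X_i$ is homotopy equivalent to the graph obtained from $\Gamma_i$ by attaching a star for each of its regions other than a bigon, with one leg for each boundary arc of the region. Let $\Sigma_1$ be the union of $\Sigma_0$ and the chords of the bigons, and let $\Sigma_2=\Sigma_0$. Each $\Sigma_i$ has two components and maps to $\Gamma_i$. The chord of a bigon maps to its turn.

\step{Step 1}{The map $\Sigma_i\to\Gamma_i$ is $\pi_1$-injective on each component. No boundary arc of a region of $X_i$ other than a bigon is homotopic in $\Gamma_i$ to the image of a path in $\Sigma_i$ joining its endpoints.}
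For $i=2$ injectivity is clear, and each arc joins the two components of $\Sigma_2$. Likewise, a syllable that is not a turn joins the two components of $\Sigma_1$.

By symmetry it remains to consider the component of $\Sigma_1$ containing the copy of $\Gamma^-$. Sliding the ends of the chords, we replace it by $\Gamma^-$ with the loops $u$ of the chosen turns attached at $N-1$. Consider the image in $\Gamma$ of a reduced path in this graph. The loops begin and end outside $\Gamma^-$, so cancellation occurs only between directly consecutive loops. By Lemma \ref{pieces} it has length less than $P$.

Hence, if the path uses a loop $u^{\pm1}$, then its reduced image contains a subword of $u^{\pm1}$ of length $P$. This proves injectivity. A turn that was not chosen contains no such subword, by Lemma \ref{pieces}, and it does not lie in $\Gamma^-$. This proves the second assertion.

\step{Step 2}{A reduced path in $\Sigma$ with endpoints in $\Sigma_0$ that uses a chord outside $\Sigma_i$ is not homotopic in $X_i$ to a path in $\Gamma_i$.}
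Each such chord borders one region of $X_i$, and it maps to a path through two different legs of the corresponding star. Let $e,e'$ be consecutive chords of this kind in our path, joined by a reduced path $\beta$ in $\Sigma_i$. Their legs can cancel only if $e$ ends and $e'$ begins on the same boundary arc of a region.

If they use the same endpoint of the arc, then $e'=e^{-1}$, and cancellation requires the nontrivial loop $\beta$ to have trivial image. If they use different endpoints, it requires the image of $\beta$ to be homotopic to the arc. Step 1 excludes both cases. So all legs survive.

\medskip
By Steps 1 and 2, each component of $\Sigma$ is $\pi_1$-injective in $X_1$ and in $X_2$. Thus $G$ is the fundamental group of a finite graph of finitely generated free groups \cite{SW}.

The element $s_1$ is represented by the edge from $0$ to $1$ followed by a crossing back to $0$. This loop consists of an arc in $X_1$ and an arc in $X_2$, and the arc in $X_i$ joins the two components of $\Sigma_i$. By Step 2, neither arc can be homotoped into $\Sigma$ within its piece. So the loop is cyclically reduced in the graph of groups, and $s_1$ is hyperbolic.
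\end{proof}

\section{Walls with few crossings}
\label{sec walls}

In this section we prove the following, which implies Theorem \ref{cubes}(ii). We keep the notation $\ell$ and $P$.

\begin{prop}
\label{cube upper}
If $\ell\leq cL$, then w.o.p.\ $\log D(G)\leq C(\ell^2/L+\log L)$.
\end{prop}

As in \cite{Wis,OW}, we obtain walls by pairing points on the boundaries of the cells. Pairings that are not antipodal were used for another purpose in \cite{MP}. We choose ours so that nearby walls of the same colour do not cross, where the colours come from a finite quotient of $F$.

Let $\kappa=\lceil C_3(\ell^2/L+\log L)\rceil$, with $C_3$ large. Embedding $F$ in $\mathrm{SL}_2(\mathbb Z)$ and reducing modulo an integer, we find a finite quotient $Q$ of $F$, with $|Q|\leq e^{C\kappa}$, in which no nontrivial element of $B(\kappa)$ dies. Mark the points at $\frac13$ and $\frac23$ on each edge of each graph labelled by $S$. A path between marked points is \emph{$Q$-closed} if it reads a closed path in the Cayley graph of $Q$. Put $M=200P$.

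\begin{lemma}
\label{pairing}
W.o.p.\ the marked points of each cyclic relator admit a pairing $p\leftrightarrow p^*$ with the following properties, where distances are measured along the cycle.
\begin{enumerate}
\item[(i)] $d(p,p^*)\geq L/6$.
\item[(ii)] If $p\neq p'$ are joined by a $Q$-closed arc of length at most $M$, then the chords $pp^*$ and $p'p'^*$ do not cross, and $d(p^*,p'^*)>M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an arc as in (ii) \emph{bad}. Extended by less than an edge, it contains a nonempty subword that is trivial in $Q$, and hence longer than $\kappa$. Given everything before the last $\lfloor\kappa/2\rfloor$ letters of a subword, at most one continuation makes it trivial in $Q$. So a relator has $j$ disjoint subwords of this kind with probability at most $L^{2j}(2n-1)^{-j\lfloor\kappa/2\rfloor}\leq e^{-j\kappa/4}$.

Take $j=\lceil8\ell/\kappa\rceil$ and $k=2j+4$. By considering every second arc, we see that w.o.p.\ no cyclic relator has more than $k$ disjoint bad arcs. If $C_3$ is large and $\ell/L$ is small, then $kM\leq10^{-4}L$.

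The bad arcs therefore lie in a set $Z$ of length at most $3kM$. Their endpoints, which we call \emph{special}, number at most $8kM$. Orient the cycle, and cut it at two points outside $Z$ into two halves whose lengths are within $L/100$ of $L/2$. The \emph{level} of a special point is the largest number of consecutive bad arcs forming a positively oriented path that ends at it. Levels are at most $2k$, and the level increases along each bad arc.

Pair the special points of each half with non-special points within $L/100$ of the middle of the other half. Do this so that the partners of higher level come first, and so that partners of different levels are more than $M$ apart. There is enough room, since this takes length at most $20kM$. Now (ii) holds. Pair the remaining points antipodally in their own cyclic order. Then (i) holds for all pairs.
\end{proof}

Assume the conclusions of Lemmas \ref{pieces} and \ref{pairing}, and let $X$ be the Cayley complex of the presentation by the cyclic relators. We have $P\leq10^{-6}L$, and distinct cells share no path of length $P$. By Greendlinger's lemma \cite[Theorem V.4.4]{LS}, every nontrivial reduced closed path in $X^{(1)}$ has a subpath of length between $0.9L$ and $L$ that runs along the boundary of a cell. In particular the boundaries of the cells are embedded.

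\begin{lemma}
\label{polygon}
Let $\alpha_1\cdots\alpha_k\beta$ be a closed path in $X^{(1)}$. Assume that the $\alpha_i$ are shortest boundary arcs between points of pairwise distinct cells, and that all but at most three of them have length at least $L/6$. Assume that $\beta$ is a reduced path, possibly trivial, that shares no subpath longer than $\Theta\leq L/100$ with a cell. Then the closed path is null-homotopic in $X^{(1)}$, and $|\alpha_i|\leq60P+\Theta$ for all $i$.
\end{lemma}

\begin{proof}
Freely reduce each maximal stretch of consecutive arcs of length at least $L/6$. This trims at most $P$ from each end of each arc. We get a polygon with at most $8$ reduced sides, and a subpath of a side of length at most $L$ meets at most $8$ arcs.

Suppose that the polygon is essential in $X^{(1)}$. Its free reduction consists of at most one subpath of each side, and it runs along some cell for a length between $0.9L$ and $L$. This part meets at most $64$ arcs. At most one of them belongs to that cell, and it contributes at most $L/2$. Thus $0.9L\leq L/2+64P+\Theta$, which is false.

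So the polygon lifts to the universal cover of $X^{(1)}$. In this tree each trimmed $\alpha_i$ is covered by the other sides, hence by parts of at most $56$ other arcs and of $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cube upper}]
Draw the chords $pp^*$ in all cells. A \emph{wall} is a component of the abstract graph formed by the marked points and the chords. A cell \emph{carries} a wall if it contains one of its chords.

We will apply Lemma \ref{polygon} to paths that \emph{follow} walls. This means that we replace each chord by the shorter boundary arc with the same endpoints, which has length at least $L/6$. In a \emph{corner} cell we pass from one part of the path to the next by a shortest boundary arc. When there are at most three corners and the cells are distinct, the lemma says that no chord is actually followed, and that the corner arcs are short.

\step{Step 1}{Each wall is a tree with at most one chord in each cell, and $1$ is separated from $s_1^j$ by $2j$ walls.}
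If the first assertion fails, take a shortest path in a wall, without backtracking, whose first and last chords lie in one cell. It has an intermediate chord, and closing it up with one corner contradicts Lemma \ref{polygon}. So a wall embeds in $X$. Since $X$ is simply connected, it separates $X$ into two components.

By Lemma \ref{pieces}, the path labelled $s_1^j$ shares no subpath longer than $P$ with a cell. So it is embedded, and by Lemma \ref{polygon} no wall meets it twice.

\step{Step 2}{For walls $W\neq W'$, the chords of $W$ whose cells carry $W'$ form a connected subset $\Sigma(W')$ of $W$, possibly empty.}
Let $\Pi\neq\Pi'$ be cells carrying both walls, such that no cell between them on $W$ carries $W'$. Follow $W$ from $\Pi$ to $\Pi'$ and return along $W'$. There are two corners, so the chords of $W$ in $\Pi$ and $\Pi'$ have a common endpoint. Moreover,
\begin{equation}
\label{exit}
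\text{this endpoint is within $60P$ of $W'$ along $\partial\Pi$.}
\end{equation}

Two walls that cross as partitions must intersect, so they have crossing chords in some cell. Let $\mathcal W$ be a finite family of pairwise crossing walls, and fix $W\in\mathcal W$.

\step{Step 3}{There is a marked point $p\in W$ such that all but at most $L$ walls of $\mathcal W$ have a marked point within $60P$ of $p$.}
Let $W',W''\in\mathcal W\setminus\{W\}$, and suppose that $\Sigma(W')\cap\Sigma(W'')=\emptyset$. Then a path in $W$ leads from a cell $\Pi'$ carrying $W'$ but not $W''$ to a cell $\Pi''$ carrying $W''$ but not $W'$. It passes through at least one intermediate cell, and these carry neither wall. From $\Pi''$ follow $W''$ to a first cell carrying $W'$, and then follow $W'$ to $\Pi'$. The cells are distinct and there are three corners, which contradicts Lemma \ref{polygon}.

So the subtrees $\Sigma(W')$ meet pairwise, and they have a common marked point $p$. Thus each $W'$ is carried by a cell $\Pi(W')$ containing $p$.

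Suppose that $\Pi(W')\neq\Pi(W'')$. From $\Pi(W')$ follow $W'$ to a first cell carrying $W''$, which may be $\Pi(W')$ itself. Then follow $W''$ to $\Pi(W'')$, and close up at $p$. By Lemma \ref{polygon}, one of $W',W''$ passes within $60P$ of $p$. So the walls that do not pass within $60P$ of $p$ are all carried by one cell, which has at most $L$ chords.

\step{Step 4}{At most $2n|Q|$ walls of $\mathcal W$ have a marked point within $60P$ of $p$.}
The Cayley graph of $Q$ has $2n|Q|$ marked points. So otherwise two walls $W',W''\in\mathcal W$ have marked points $p',p''$ joined by a reduced $Q$-closed path $\beta$ of length at most $120P$. Let $\Pi_*$ be a cell in which their chords cross.

Follow $W'$ from $p'$ towards $\Pi_*$, up to the first cell $\Pi$ carrying $W''$. Then follow $W''$ to $p''$, and close up with $\beta$. By Lemma \ref{polygon}, the points $p',p''$ lie on $\partial\Pi$, and they are joined there by an arc of length at most $180P$ homotopic to $\beta$ in $X^{(1)}$. This arc is $Q$-closed.

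By Lemma \ref{pairing}(ii), the chords of $W'$ and $W''$ in $\Pi$ do not cross, so $\Pi\neq\Pi_*$. Hence $W'$ continues towards $\Pi_*$ through $p'^*$. By (\ref{exit}), the point $p'^*$ is within $60P$ of $p''$ or of $p''^*$ along $\partial\Pi$. The first case contradicts Lemma \ref{pairing}(i), and the second contradicts Lemma \ref{pairing}(ii).

\medskip
The walls turn the set of vertices and edge midpoints of $X$ into a space with walls, on which $G$ acts. The dual cube complex \cite{Sag,Nic,CN} is $\mathrm{CAT}(0)$, its dimension is the largest number of pairwise crossing walls, and the combinatorial distance between points of the space is the number of walls separating them. By Step 1 the orbits of $G$ are unbounded. By Steps 3 and 4 we conclude that $D(G)\leq L+2n|Q|\leq e^{C\kappa}$.
\end{proof}

\begin{thebibliography}{DGP}
\bibitem[AS]{AS} N. Alon and J. H. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.
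\bibitem[Ash]{Ash} C. J. Ashcroft, \emph{Random groups do not have Property (T) at densities below 1/4}, arXiv:2206.14616.
\bibitem[BF]{BF} E. Breuillard and K. Fujiwara, \emph{On the joint spectral radius for isometries of non-positively curved spaces and uniform growth}, Ann. Inst. Fourier 71 (2021).
\bibitem[CN]{CN} I. Chatterji and G. Niblo, \emph{From wall spaces to $\mathrm{CAT}(0)$ cube complexes}, Internat. J. Algebra Comput. 15 (2005).
\bibitem[CM]{CM} E. Clement and J. M. Mackay, \emph{Property FA for random $\ell$-gonal groups}, arXiv:2505.07424.
\bibitem[DGP]{DGP} F. Dahmani, V. Guirardel and P. Przytycki, \emph{No-splitting property and boundaries of random groups}, arXiv:0904.3854; published as \emph{Random groups do not split}, Math. Ann. 349 (2011).
\bibitem[Dun]{Dun} M. J. Dunwoody, \emph{The accessibility of finitely presented groups}, Invent. Math. 81 (1985).
\bibitem[Gro]{Gro} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.
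\bibitem[LS]{LS} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.
\bibitem[MP]{MP} J. M. Mackay and P. Przytycki, \emph{Balanced walls for random groups}, Michigan Math. J. 64 (2015).
\bibitem[MS]{MS} T. S. Motzkin and E. G. Straus, \emph{Maxima for graphs and a new proof of a theorem of Tur\'an}, Canad. J. Math. 17 (1965).
\bibitem[Mun]{Mun} Z. Munro, \emph{Random groups are not $n$-cubulated}, arXiv:2403.08522.
\bibitem[Nic]{Nic} B. Nica, \emph{Cubulating spaces with walls}, Algebr. Geom. Topol. 4 (2004).
\bibitem[OW]{OW} Y. Ollivier and D. T. Wise, \emph{Cubulating random groups at density less than 1/6}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem[Opp]{Opp} I. Oppenheim, \emph{The property (T) threshold for random groups and Banach fixed point properties}, arXiv:2609.21255.
\bibitem[Pri]{Pri} S. J. Pride, \emph{Some finitely presented groups of cohomological dimension two with property (FA)}, J. Pure Appl. Algebra 29 (1983).
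\bibitem[Sag]{Sag} M. Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995).
\bibitem[SW]{SW} P. Scott and T. Wall, \emph{Topological methods in group theory}, London Math. Soc. Lecture Note Ser. 36, 1979.
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Trees}, Springer, 1980.
\bibitem[Wis]{Wis} D. T. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004).
\end{thebibliography}

\end{document}
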